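\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Oi}{\Omega^{\mathrm{inv}}}
\newcommand{\Or}{\Omega^{\mathrm{res}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[2]{\medskip\noindent{\bf Step~#1 (#2).}\ }

\begin{document}

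\title[Trait-dependent turnover in the multitype contact process]
{Trait-dependent turnover in the multitype contact process:\\ Counterexamples to Neuhauser's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Neuhauser conjectured in 1992 that of two competing contact processes with the same dispersal, the one with the larger ratio of birth rate to death rate drives out the other. We show that this is false for every pair of unequal death rates. For the nearest neighbour process on $\Z$ we determine the first correction to the conjectured phase boundary at high birth rates, and find that the type with the faster turnover can take over although its ratio is smaller. In every dimension we give symmetric finite range dispersal kernels for which the two types coexist on an open set of birth rates. The proofs treat the death rate as a trait-dependent branching rate and expand the generator on polynomials. In both settings the turnover first matters at fourth order.
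\end{abstract}

\maketitle
{\tiny\tableofcontents}

\section{Introduction and Motivation}

Two strains of a pathogen that compete for the same hosts may differ in how many new cases an infection causes, and also in how long an infection lasts. In a well-mixed infinite population only the first quantity decides the outcome. The strain with the larger reproduction ratio excludes the other one, however fast or slow the two life cycles are. This is the simplest instance of the competitive exclusion principle.

The standard spatial version of this competition is the multitype contact process of Neuhauser \cite{Neu92}. Each site of $\Z^d$ holds at most one individual. Individuals die at a rate depending on their type, and place offspring on vacant sites according to a dispersal kernel that is common to both types. Neuhauser proved that if the death rates are equal, then the type with the larger birth rate drives out the other one. She conjectured that for unequal death rates the winner is the type with the larger ratio of birth rate to death rate. Durrett poses the question for general common dispersal kernels in \cite[Problem~1]{Dur09}.

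The case of equal death rates has since been studied in depth, see for example \cite{Val10,MPV19}. The methods used there rest on a dual process which needs the two types to share their death marks. For unequal death rates, Stover \cite{Sto20} gave a sufficient condition for the survival of the type with the larger ratio, and de Oliveira and Dickman \cite{OD17} simulated two types with equal ratios and different clocks. Coexistence has been proved after changing the model, for example by adding forest fires \cite{CD06} or seasons \cite{CDL09}, or by replacing the lattice with a tree \cite{CS09}. To our knowledge the conjecture itself has remained open.

In this paper we disprove it in two ways. On the line, with nearest neighbour dispersal, the type with the smaller ratio can exclude the other one (Theorem~\ref{T:line}). In every dimension, with a dispersal kernel that has a short and a long range part, the exclusion principle itself fails (Theorem~\ref{T:coex}).

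That turnover can matter is suggested by the work of Kliem and Winter \cite{KW17} on virus phylogenies. There each trait has a natural branching rate, which enters births and deaths alike and so cancels from the mean growth. When the generator is applied to polynomials in a finite sample, this rate nevertheless leaves a term that reweighs the sampling measure. The pace of the life cycle thus acts like selection. Kliem and Winter control the heterogeneous rates by a comparison in which they are replaced by their extreme values. The underlying biological effect goes back to Gillespie \cite{Gil74}; compare also \cite{PQ07} for competing types with equal ratios in a finite well-mixed population.

Our argument on the lattice has parallels with that of Kliem and Winter. The death rate plays the role of the natural branching rate, products of site indicators play the role of the polynomials, and the comparison is with a percolation model that ignores the types. We use neither the metric measure spaces nor any theorem of \cite{KW17}. The new difficulty is that in an infinite population the reweighing cancels through three orders of perturbation theory. The conjecture is therefore a very good approximation in the regimes we study, and it fails only at the fourth order.

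Several other ingredients are classical. Series expansions for the contact process are common in the physics literature \cite{JD93}. An interface between two types resembles the boundary modified contact process of \cite{DS00}. Long range limits go back to \cite{BDS89}, dispersal on two scales appears in \cite{DJ07}, and the route from mutual invasion to coexistence follows \cite{Dur95,Dur02}.

Section~\ref{S:model} defines the model and states the two theorems. Section~\ref{S:moments} bounds the vacant sites near an interface on the line, and Section~\ref{S:generator} computes the speed of that interface. Section~\ref{S:invasion} computes the reproduction number of a rare type under dispersal on two scales. Section~\ref{S:proofs} deduces the theorems.

\section{The model}\label{S:model}

\subsection{The particle system}
Fix a symmetric, finitely supported \emph{dispersal kernel} $k:\Z^d\to[0,\infty)$, \emph{death rates} $\delta_1,\delta_2>0$ and \emph{reproduction ratios} $R_1,R_2>0$. The multitype contact process $(\xi_t)_{t\ge0}$ takes values in $\{0,1,2\}^{\Z^d}$, where $0$ stands for a vacant site. At the site $x$ it has the following transitions, for $i=1,2$.
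\begin{itemize}
\item {\bf Death.} $i\to0$ at rate $\delta_i$.
\item {\bf Birth.} $0\to i$ at rate $\delta_iR_i\sum_yk(x-y)\1\{\xi(y)=i\}$.
\end{itemize}
Thus $\delta_i$ is the speed of the clock of type $i$. It has no influence on the equilibria of that type when the other one is absent.

We use the graphical representation by independent Poisson processes. An \emph{$i$-cross} falls on each site at rate $\delta_i$ and kills an occupant of type $i$. An \emph{$i$-arrow} points from $y$ to $x$ at rate $\delta_iR_ik(x-y)$, and places type $i$ on $x$ if $y$ has type $i$ and $x$ is vacant.

\begin{remark}[Monotonicity]\label{R:mono}
Order the states by $2<0<1$. Each cross and each arrow acts on configurations as a monotone map, and a $1$-arrow can only raise a configuration. The process is therefore increasing in its initial configuration and in $R_1$. This is well known, compare \cite{Sto20}.
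\end{remark}

\begin{conjecture}[Neuhauser]\label{C:N}
If $R_1>R_2$ and the initial law is translation invariant with a positive density of type $1$, then $\PP(\xi_t(0)=2)\to0$. The same holds with the types exchanged.
\end{conjecture}

\subsection{Nearest neighbour dispersal on the line}

\begin{definition}[Taking over]
Let $d=1$. Type $i$ \emph{takes over} if there is a $v>0$ such that the following holds for every initial configuration with infinitely many individuals of type $i$. Almost surely the other type is absent from $[-vt,vt]$ for all large $t$, and $\liminf_{t\to\infty}\PP(\xi_t(0)=i)>0$.
\end{definition}

\begin{theorem}[The phase boundary on the line]\label{T:line}
Let $d=1$ and $k(z)=\1\{|z|=1\}$. Given $\delta_1,\delta_2>0$, put $a:=\delta_1/(\delta_1+\delta_2)$, $b:=1-a$ and
\begin{equation}\label{e:c}
 c:=\frac{3(a-b)(5+28ab)}{64\,(3+4ab)^2}.
\end{equation}
There is a $K<\infty$ such that for all sufficiently large $R_2$,
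\begin{itemize}
\item[(i)] type $1$ takes over if $R_1\ge R_2-cR_2^{-3}+KR_2^{-4}$,
\item[(ii)] type $2$ takes over if $R_1\le R_2-cR_2^{-3}-KR_2^{-4}$.
\end{itemize}
\end{theorem}

If $\delta_1>\delta_2$, then $c>0$, and (i) applies to an interval of values $R_1<R_2$. So Conjecture~\ref{C:N} fails in Neuhauser's nearest neighbour model whenever the death rates differ.

\subsection{Dispersal on two scales}
For $0<p<\frac1{2d}$ and $L\in\mathbb N$ put $w:=1-2dp$, $\Lambda_L:=([-L,L]\cap\Z)^d\setminus\{0\}$ and
\begin{equation}\label{e:kernel}
 k(z):=p\,\1\{|z|_1=1\}+w\,|\Lambda_L|^{-1}\1\{z\in\Lambda_L\}.
\end{equation}
This is a probability kernel with all the symmetries of the lattice.

\begin{definition}[Persistence]
Type $i$ \emph{persists} if $\liminf_{t\to\infty}\PP(\xi_t(0)=i)>0$ for every translation invariant product initial law with a positive density of type $i$.
\end{definition}

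\begin{theorem}[Coexistence]\label{T:coex}
Let $d\ge1$, $\delta_1>\delta_2>0$ and $R>1$, and use the kernel \eqref{e:kernel}. For all sufficiently small $p$ and all $L\ge L_0(p)$, the following holds for all $(R_1,R_2)$ in a neighbourhood of $(R,R)$.
\begin{itemize}
\item[(i)] Type $2$ persists.
\item[(ii)] If $R^2(\delta_1-\delta_2)>4\delta_1+2R\delta_2$, then both types persist, and there is a translation invariant stationary law under which both types are almost surely present.
\end{itemize}
\end{theorem}

The neighbourhood contains pairs with $R_1>R_2$, so (i) refutes Conjecture~\ref{C:N} in every dimension. The condition in (ii) holds for all large $R$. For $\delta_1=2\delta_2$ it reads $R>4$.

\begin{remark}[Scope]
Neither fast nor slow turnover is favoured in general: Theorem~\ref{T:line} favours the fast type and Theorem~\ref{T:coex}(i) the slow one. The parameter regions that we obtain are thin, and we do not make $K$ or $L_0$ explicit. We do not decide what happens for the nearest neighbour kernel in $d\ge2$.
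\end{remark}

\section{Uniform moment bounds for the vacant sites}\label{S:moments}

In this section and the next we are in the setting of Theorem~\ref{T:line}, with
\[
 R_2=\eps^{-1},\qquad R_1=(1+\theta\eps^4)\eps^{-1},\qquad|\theta|\le1.
\]
We multiply all rates by $\eps/(\delta_1+\delta_2)$. Type $1$ then dies at rate $\eps a$ and gives birth at rate $a(1+\theta\eps^4)$ per neighbour. For type $2$ the rates are $\eps b$ and $b$. Constants may depend on $a$ but not on $\theta$.

A \emph{marker} is an adapted process $(z_t)$ in $\Z+\frac12$ with jumps $\pm1$ of total intensity at most $2$. We call a process $Y$ \emph{negligible} if $\E\sup_{s\le t}Y_s^2\le C(1+t)$, where $C$ may depend on $\eps$ but not on the initial configuration or the marker.

\begin{proposition}[Vacancies near a marker]\label{P:crude}
There are constants $C_m$ such that for all small $\eps$ the following holds with $u_m:=C_m\eps^{m/400-1/2}$. If all sites are initially occupied, then $\PP(\xi_t(x)=0)\le\frac12$ for all $x$ and $t$. Moreover, for every marker and every $A\subset\Z+\frac12$ with $m\ge1$ elements there is a negligible $Y$ with
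\[
 \int_0^t\1\{\xi_s\equiv0\text{ on }z_s+A\}\,ds\le u_mt+Y_t,\qquad t\ge0.
\]
\end{proposition}

\begin{proof}
Extend the graphical representation to negative times, put $z_s:=z_0$ for $s<0$, and let $\tau:=\eps^{-1/2}$. Call $(x,j)\in\Z^2$ \emph{good} if no cross falls on $x-1,x,x+1$ during $[(j-1)\tau,(j+1)\tau]$, and arrows of both types point from both neighbours to $x$ during $[(j-1)\tau,j\tau]$. For small $\eps$ a point is bad with probability at most $q:=7\sqrt\eps$. Any $r$ points include at least $r/15$ whose states are independent.

The \emph{cluster} of $(x,j)$ is the smallest set that contains $(x,j)$ and, with each of its good points $(y,i)$, also $(y\pm1,i-1)$. Let $j-h(x,j)$ be its lowest level. If $h(x,j)>j\ge0$, there is a chain of good points $(x_i,i)$, $0\le i\le j$, with $x_j=x$ and $|x_i-x_{i-1}|=1$. By induction $x_i$ is occupied throughout $[i\tau,(i+1)\tau]$, whatever the types are. Hence
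\begin{equation}\label{e:vacant}
 x\text{ is vacant at some time in }[j\tau,(j+1)\tau]\quad\Longrightarrow\quad h(x,j)<\infty .
\end{equation}

We bound $\PP(h(x,j)=n)$ by the contour argument of \cite{Dur84}. Surround each point of the cluster by the $\ell^1$-ball of radius one. The outer boundary of the union is a closed path through $(x,j+1)$ with $r\ge n+1$ segments. Half of these segments are lower sides of balls, and the centre of such a ball is bad. So the path determines at least $r/4$ bad points, and for small $\eps$,
\[
 \PP(h(x,j)=n)\le\sum_{r\ge n+1}4^rq^{r/60}\le\eps^{(n+1)/200}.
\]
With \eqref{e:vacant} this gives the first claim. Further, if $h(x,j)\le n$, then one of the points $(x+i,j-i)$, $0\le i\le n$, is bad. Different $x$ give different points. Taking a geometric mean, we get for every set $B$ of $m$ sites
\begin{equation}\label{e:height}
 \PP\big(\max_{x\in B}h(x,j)=n\big)\le\min\big\{m\eps^{(n+1)/200},(n+1)^mq^{m/15}\big\}\le C_m'(n+1)^m\eps^{(n+m)/400}.
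\end{equation}
This event depends only on the marks between the times $s_{j,n}:=(j-n-1)\tau$ and $(j+1)\tau$.

Let $E_{j,n}$ be the event that the marker jumps more than $5(n+2)\tau$ times in this time interval, or that the event in \eqref{e:height} occurs for $B=z+A$ with some $z$ within distance $5(n+2)\tau$ of $z_{s_{j,n}}$. By a Poisson tail bound and \eqref{e:height}, the conditional probability $P_{j,n}$ of $E_{j,n}$ given the past up to $s_{j,n}$ is at most
\[
 \pi_n:=e^{-(n+2)\tau}+11(n+2)\tau\,C_m'(n+1)^m\eps^{(n+m)/400}.
\]
We have $\sum_n\pi_n\le u_m$ for a suitable $C_m$. By \eqref{e:vacant} the integral in the statement is at most $\tau\sum_{0\le j\le t/\tau}\sum_n\1_{E_{j,n}}$. So the inequality holds with
\[
 Y_t:=\tau u_m+\tau\sum_{n\ge0}\ \sum_{0\le j\le t/\tau}(\1_{E_{j,n}}-P_{j,n}).
\]
For fixed $n$, the terms with $j$ in a fixed residue class modulo $n+2$ are martingale differences with variance at most $\pi_n$. Doob's inequality and $\sum_n(n+2)\sqrt{\pi_n}<\infty$ show that $Y$ is negligible.
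\end{proof}

Nearest neighbour births preserve the spatial order of the types. We can therefore separate type $1$ on the left from type $2$ on the right by a marker, which moves one step whenever a birth crosses it, in the direction of that birth. Seen from the marker, the state is a configuration $\eta\in\{0,1\}^{\Z+1/2}$, where $\eta(u)=1$ means that $u$ is \emph{vacant}. Let $\CL$ be the generator of this process on local functions. The drift of the marker is
\[
 V(\eta):=a(1+\theta\eps^4)\big(1-\eta(-\tfrac12)\big)\eta(\tfrac12)-b\,\eta(-\tfrac12)\big(1-\eta(\tfrac12)\big).
\]
We write $\eta_A:=\prod_{u\in A}\eta(u)$.

\begin{definition}[Admissible laws]
A probability measure $\mu$ on $\{0,1\}^{\Z+1/2}$ is \emph{admissible} if $\mu(\CL F)=0$ for all local $F$, and $\mu(\eta_A)\le u_{|A|}$ for all finite non-empty $A$.
\end{definition}

All $O$-terms in the rest of this section and in the next one are uniform over admissible laws.

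\begin{lemma}[Moment bounds]\label{L:moments}
For every finite $A$ we have $\mu(\eta_A)=O(\eps^{|A|})$.
\end{lemma}

\begin{proof}
Let $A\neq\emptyset$ and $u^*:=\max A+1$. If $A$ is vacant and $u^*$ is occupied, then $u^*$ gives birth onto $\max A$ at rate at least $\min(a,b)/2$. A birth that does not cross the marker cannot increase $\eta_A$. After a birth that crosses the marker, $\eta_A=1$ is possible only if a translate of $A$, and in addition the site being filled, were vacant before. Hence $\mu(\CL\eta_A)=0$ gives
\[
 \mu(\eta_A)\le C\big(\mu(\eta_{A\cup\{u^*\}})+\mu(\eta_{A'})+\mu(\eta_{A''})\big)+C\eps\sum_{u\in A}\mu(\eta_{A\setminus\{u\}})
\]
for two sets $A',A''$ with $|A|+1$ elements. Suppose that $\mu(\eta_B)=O(\eps^{m-1})$ whenever $|B|\ge m-1$, which is trivial for $m=1$. If $|A|\ge m$, then $N$ iterations of the inequality give $\mu(\eta_A)=O(\eps^m+u_{|A|+N})$. This is $O(\eps^m)$ for large $N$.
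\end{proof}

\section{Expansion of the generator at an interface}\label{S:generator}

\begin{proposition}[Speed of the interface]\label{P:speed}
For admissible $\mu$ we have
\[
 \mu(V)=ab\,(\theta+c)\,\eps^5+O(\eps^6).
\]
\end{proposition}

\begin{proof}
We write $\E$ and $\Cov$ for expectation and covariance under $\mu$.

\step0{Coordinates}
Let $\ell$ and $\ell'$ be the numbers of consecutive vacant sites immediately to the left and to the right of the marker. The \emph{gap} has length $g:=\ell+\ell'$, and the two individuals that border it are the \emph{fronts}. For $i\ge1$ let $x_i$ and $y_i$ indicate that the site at distance $i$ behind the left and the right front, respectively, is vacant. Put $x_0:=0$, $x_A:=\prod_{i\in A}x_i$ and $\psi_n:=\1\{g\ge n\}$. The \emph{monomial} $x_A\psi_ny_B$ has \emph{degree} $|A|+n+|B|$.

To make these functions local, we declare all sites outside a large window to be occupied. If the window is large enough, this does not affect a given formula below unless there are at least seven vacant sites within distance one of the window. By Lemma~\ref{L:moments} the error is $O(\eps^7)$, and we suppress it. The same lemma shows that a monomial of degree $m$ has expectation $O(\eps^m)$.

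Put $J:=\min\{i\ge1:x_i=0\}$, $(Sx)_i:=x_{i-1}$ and $(Dx)_i:=x_{i+J}$. A birth from the left front into the gap sends $(x,g)$ to $(Sx,g-1)$. The death of that front sends $(x,g)$ to $(Dx,g+J)$. We have
\begin{equation}\label{e:SD}
 x_A\circ S=x_{A-1},\qquad x_A\circ D=\sum_{j\ge1}x_{[1,j-1]}(1-x_j)x_{A+j}.
\end{equation}
Let $U_n:=\1\{g<n\le g+J\}$, so that $U_1=1-\psi_1$ and $U_2=\psi_1-\psi_2+(1-\psi_1)x_1$. Define $J'$ and $U_n'$ in the same way from $y$.

Let $r(A)$ be the number of maximal intervals of $A$. We write $\sum_{\partial A}$ for the sum over all pairs $(i,j)$ with $i\in A$, $j\notin A$ and $|i-j|=1$. Put
\[
 Hx_A:=-2r(A)x_A+\sum_{\partial A}x_{A\cup\{j\}},\qquad
 Qx_A:=\sum_{i\in A}(x_{A\setminus\{i\}}-x_A)+x_A\circ D-x_A .
\]
These describe the births behind the left front and the deaths of type $1$. Let $G$ be the generator for $\theta=0$. For $\phi=x_A$, $\chi:=\phi\circ S-\phi$ and $n\ge1$,
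\begin{align}
 G\phi&=a\big[(H+\eps Q)\phi+\psi_1\chi\big],\label{e:G1}\\
 G\psi_n&=\psi_{n+1}-\psi_n+\eps(aU_n+bU_n'),\label{e:G2}\\
 G(\phi\psi_n)&=a\big[\psi_n(H+\eps Q)\phi+\eps(\phi\circ D)U_n+\psi_{n+1}\chi\big]+\phi\big[\psi_{n+1}-\psi_n+\eps bU_n'\big].\label{e:G3}
\end{align}
Every formula has a mirror image, in which $(x,a)$ and $(y,b)$ are exchanged. A birth needs a vacant site, so the factor $1+\theta\eps^4$ changes expectations by $O(\eps^5)$. Hence $\E[GF]=O(\eps^5)$ for every monomial $F$.

Abbreviate $f_A:=\E x_A$, $m_n:=\E\psi_n$ and $C_n(\phi):=\Cov(\phi,\psi_n)$, and write $f_{12}$ for $f_{\{1,2\}}$ and so on. From \eqref{e:G1},
\begin{multline}\label{e:one}
 \big(2r(A)+\eps(|A|+1)+m_1\big)f_A=\sum_{\partial A}f_{A\cup\{j\}}+\eps\sum_{i\in A}f_{A\setminus\{i\}}+\eps\,\E[x_A\circ D]\\
 +m_1f_{A-1}+C_1(x_{A-1}-x_A)+O(\eps^5).
\end{multline}
The clock $a$ has cancelled from this equation. It can act only through the covariance $C_1$, which is the reweighing term that we have to compute.

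\step1{Leading order}
Define $\omega_0=\gamma_0:=1$ and
\[
 2\omega_n:=\sum_{j=1}^n\omega_{j-1}\omega_{n-j},\qquad\gamma_n:=\sum_{j=1}^n\omega_{j-1}\gamma_{n-j}.
\]
Thus $(\omega_1,\omega_2,\omega_3)=(\frac12,\frac12,\frac58)$ and $(\gamma_1,\gamma_2,\gamma_3)=(1,\frac32,\frac52)$. Let $\omega(A)$ be the product of $\omega_{|I|}$ over the maximal intervals $I$ of $A$. Then $\sum_{i\in A}\omega(A\setminus\{i\})=2r(A)\omega(A)$. We claim that for $M=x_A\psi_ny_B$ of degree $m\le4$,
\begin{equation}\label{e:lead}
 \E M=\omega(A)\gamma_n\omega(B)\,\eps^m+O(\eps^{m+1}).
\end{equation}
Indeed, the part of $GM$ without a factor $\eps$ equals $-\Theta M$ plus monomials of higher degree, where $\Theta:=2ar(A)+2br(B)+\1\{n\ge1\}$. The part with a factor $\eps$ consists of monomials of degree at least $m-1$. Those of degree $m-1$ are
\[
 \eps a\Big(\sum_{i\in A}x_{A\setminus\{i\}}\psi_n+\sum_{j=1}^nx_{[1,j-1]}x_{A+j}\psi_{n-j}\Big)y_B
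\]
and their mirror images. By induction on $m$ their total expectation is $\Theta\,\omega(A)\gamma_n\omega(B)\eps^m+O(\eps^{m+1})$. This proves \eqref{e:lead}.

We call $\Cov(x_A,\psi_ny_B)$ and $\Cov(y_B,x_A\psi_n)$ \emph{cross covariances} of degree $|A|+n+|B|$. By \eqref{e:lead} they are $O(\eps^3)$ in degree $2$, $O(\eps^4)$ in degree $3$, and $O(\eps^5)$ in all higher degrees.

\step2{The next order}
Modulo $O(\eps^3)$, equation \eqref{e:one} gives $(2+3\eps)f_1=\eps+\eps^2$, and $(2+3\eps)f_i=\eps+2\eps^2$ for $i\ge2$. With \eqref{e:SD} we get, for $i\ge2$ and modulo $O(\eps^3)$,
\begin{equation}\label{e:second}
 f_1=\tfrac12\eps-\tfrac14\eps^2,\qquad \E[x_1\circ D]=\tfrac12\eps,\qquad f_i=\E[x_i\circ D]=\tfrac12\eps+\tfrac14\eps^2.
\end{equation}
The same values hold for $y$. From \eqref{e:G2} we have $m_1-m_2=\eps(1-m_1)+O(\eps^5)$ and $m_2-m_3=\eps(m_1-m_2+(1-m_1)f_1)+O(\eps^4)$. Hence
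\begin{equation}\label{e:m}
\begin{gathered}
 m_1=\eps+\tfrac12\eps^2+O(\eps^3),\qquad m_2=\tfrac32\eps^2+\tfrac34\eps^3+O(\eps^4),\\
 m_2-m_1^2=\tfrac12\eps^2-\tfrac14\eps^3+O(\eps^4),\qquad m_3-m_2m_1=\eps^3+O(\eps^4).
\end{gathered}
\end{equation}

\step3{All cross covariances are $O(\eps^4)$}
Take expectations in \eqref{e:G3} and subtract $m_n\E[G\phi]+\E[\phi]\E[G\psi_n]$. This yields
\begin{equation}\label{e:cov}
 C_n(\phi)-C_{n+1}(\phi)-aC_n(H\phi)-aC_{n+1}(\chi)=a\,s_n(\phi)+e+O(\eps^5),
\end{equation}
with the source
\[
 s_n(\phi):=(m_{n+1}-m_nm_1)\E\chi+\eps\,\E\big[(\phi\circ D-\E\phi)U_n\big]
\]
and the remainder $e:=a\eps C_n(Q\phi)-am_nC_1(\chi)+b\eps\Cov(\phi,U_n')$. The remainder is a combination of cross covariances with coefficients $O(\eps)$.

For $n=1$ and $\phi=x_i$ the left side of \eqref{e:cov} is $(1+2a)C_1(x_i)+O(\eps^4)$, and
\[
 s_1(x_i)=\tfrac12\eps^2(f_{i-1}-f_i)+\eps(1-m_1)\big(\E[x_i\circ D]-f_i\big)+O(\eps^4),
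\]
where $\E x_0=0$ takes the place of $f_0$. By \eqref{e:second} both terms are $O(\eps^4)$ if $i\ge2$. If $i=1$, they are $-\frac14\eps^3$ and $\frac14\eps^3$ to leading order and cancel. So $C_1(x_i)=O(\eps^4)$, and likewise $C_1(y_i)=O(\eps^4)$.

No transition changes both $x$ and $y$. Therefore $\Cov(y_j,Gx_i)+\Cov(x_i,Gy_j)=O(\eps^5)$. By \eqref{e:G1} and Step~1 the left side is $-2\Cov(x_i,y_j)+O(\eps^4)$. This settles all cross covariances of degree $2$. From now on $e=O(\eps^5)$.

\step4{Third order behind the front}
All identities in this step hold modulo $O(\eps^4)$. Five instances of \eqref{e:one} are
\begin{align*}
 (2+4\eps)f_{12}&=f_{123}+\eps(f_1+f_2+f_{23}),\\
 (2+4\eps)f_{23}&=f_{123}+f_{234}+\eps(f_2+f_3+f_{34}+f_{12}),\\
 (4+4\eps)f_{13}&=2f_{123}+f_{134}+\eps(f_1+f_3+f_{24}),\\
 (2+2\eps+m_1)f_1&=f_{12}+\eps+\eps\,\E[x_1\circ D],\\
 (2+2\eps+m_1)f_2&=f_{12}+f_{23}+\eps+\eps\,\E[x_2\circ D]+m_1f_1.
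\end{align*}
Solving them in this order, with \eqref{e:lead}, \eqref{e:second} and \eqref{e:m}, we find
\begin{gather*}
 f_{12}=\tfrac12\eps^2-\tfrac7{16}\eps^3,\qquad f_{23}=\tfrac12\eps^2+\tfrac38\eps^3,\qquad f_{13}=\tfrac14\eps^2+\tfrac3{16}\eps^3,\\
 f_1=\tfrac12\eps-\tfrac14\eps^2+\tfrac1{32}\eps^3,\qquad f_2=\tfrac12\eps+\tfrac14\eps^2-\tfrac{13}{32}\eps^3.
\end{gather*}
Since $f_{123}=\frac58\eps^3$ and $f_{124}=f_{134}=\frac14\eps^3$, formula \eqref{e:SD} now gives
\begin{align*}
 \E[x_1\circ D]-f_1&=f_2-f_{12}+f_{13}-f_{123}+f_{124}-f_1=\tfrac14\eps^2-\tfrac3{16}\eps^3,\\
 \E[x_{12}\circ D]-f_{12}&=f_{23}-f_{123}+f_{134}-f_{12}=\tfrac7{16}\eps^3,\\
 \E[x_1\cdot(x_1\circ D)]-f_1^2&=f_{13}-f_{123}+f_{124}-f_1^2=\tfrac1{16}\eps^3.
\end{align*}

\step5{The reweighing term}
All identities in this step hold modulo $O(\eps^5)$. By Step~3 we may factor $\psi_1$ and $\psi_2$ out of the expectations in $s_n$. Step~4 and \eqref{e:m} then yield
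\begin{align*}
 s_1(x_1)&=-(\tfrac12\eps^2-\tfrac14\eps^3)(\tfrac12\eps-\tfrac14\eps^2)+\eps(1-\eps)(\tfrac14\eps^2-\tfrac3{16}\eps^3)=-\tfrac3{16}\eps^4,\\
 s_1(x_{12})&=(-\tfrac14+\tfrac7{16})\eps^4=\tfrac3{16}\eps^4,\\
 s_2(x_1)&=(-\tfrac12+\tfrac14+\tfrac1{16})\eps^4=-\tfrac3{16}\eps^4.
\end{align*}
For $\phi=x_1$ and $\phi=x_{12}$ we have $\chi=-\phi$. Dropping cross covariances of degree $4$ from \eqref{e:cov}, we obtain
\begin{gather*}
 (1+2a)C_1(x_{12})=\tfrac{3a}{16}\eps^4,\qquad(1+2a)C_2(x_1)=-\tfrac{3a}{16}\eps^4,\\
 (1+2a)C_1(x_1)=(1-a)C_2(x_1)+aC_1(x_{12})-\tfrac{3a}{16}\eps^4.
\end{gather*}
Therefore
\begin{equation}\label{e:reweigh}
 C_1(x_{12})=\frac{3a\,\eps^4}{16(1+2a)},\qquad C_1(x_1)=-\frac{3a\,\eps^4}{8(1+2a)^2}.
\end{equation}

\step6{The speed}
Put $\Delta_A:=\E x_A-\E y_A$ and subtract from \eqref{e:one} its mirror image. Both equations contain the same $m_1$, so
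\begin{equation}\label{e:diff}
 2r(A)\Delta_A=\sum_{\partial A}\Delta_{A\cup\{j\}}+C_1(x_{A-1}-x_A)-C_1(y_{A-1}-y_A)+e'+O(\eps^5),
\end{equation}
where $e'$ is a finite combination of the $\Delta_B$ with coefficients $O(\eps)$. Suppose that all $\Delta_B$ are $O(\eps^l)$ for some $l\le3$. Then \eqref{e:diff} and downward induction on $|A|$, starting from $|A|\ge4$, show that all $\Delta_A$ are $O(\eps^{l+1})$. Hence all $\Delta_A$ are $O(\eps^4)$, and $e'=O(\eps^5)$.

Modulo $O(\eps^5)$ we have $\Delta_{1234}=0$ by \eqref{e:lead}. Then \eqref{e:diff} gives $\Delta_{123}=0$ and
\[
 2\Delta_{12}=C_1(y_{12})-C_1(x_{12}),\qquad2\Delta_1=\Delta_{12}+C_1(y_1)-C_1(x_1).
\]
As $J=1+x_1+x_{12}+x_{123}+\cdots$, we conclude from \eqref{e:reweigh} and its mirror image that
\[
 \E[J-J']=\big(\kappa(a)-\kappa(b)\big)\eps^4+O(\eps^5),\qquad\kappa(a):=\frac{3a(1-6a)}{64(1+2a)^2}.
\]
Since $a+b=1$, we have $(1+2a)(1+2b)=3+4ab$ and
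\[
 a(1-6a)(1+2b)^2-b(1-6b)(1+2a)^2=-(a-b)(5+28ab).
\]
Thus $\kappa(a)-\kappa(b)=-c$.

Finally, the fronts sit at distances $\ell+\frac12$ and $\ell'+\frac12$ from the marker. Their drifts are
\[
 V-\CL\ell=a(1+\theta\eps^4)\psi_1-\eps aJ,\qquad V+\CL\ell'=-b\psi_1+\eps bJ'.
\]
Take expectations, divide by $a$ and by $b$, respectively, and add. This gives
\[
 \frac{\mu(V)}{ab}=\theta\eps^4m_1-\eps\,\E[J-J']+O(\eps^7)=(\theta+c)\eps^5+O(\eps^6).\qedhere
\]
\end{proof}

\section{The invasion condition}\label{S:invasion}

We turn to the kernel \eqref{e:kernel}, with $R_1=R_2=R>1$. One of the types is called the \emph{invader} and the other one the \emph{resident}. In this section $a$ and $b$ denote their respective death rates. We take $p$ so small that $Rw>1$ and $2dpR\le\frac12$. The two summands in \eqref{e:kernel} give rise to \emph{short} and \emph{long} arrows.

\subsection{The long range limit}
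Start with one invader, the \emph{seed}, and with residents on all other sites. The \emph{exploration} of the seed up to time $T$ has two stages, and both ignore the crosses. First follow all invader arrows forward in time from the seed, and let $F$ be the set of sites reached. Then follow all arrows backward in time from $F\times\{T\}$. No invader leaves $F$ before time $T$, and the marks met in the second stage determine the process on $F\times[0,T]$.

In the \emph{limit exploration}, each long arrow that is met for the first time leads to a new copy of $\Z^d$ with independent marks. Each copy has a position in $\R^d$. It differs from the position of the previous copy by an independent vector that is uniform on $[-1,1]^d$.

\begin{lemma}[Long range limit]\label{L:limit}
Fix $T$ and $N$. For each $L$ take $N$ seeds at mutual distances at least $\sqrt L$, whose positions divided by $L$ converge. Explore each of them on the same graphical representation. As $L\to\infty$, with positions divided by $L$, these explorations converge in law to $N$ independent limit explorations. With probability tending to one, sites in different copies, other than two copies containing seeds, are at distance at least $\sqrt L$.
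\end{lemma}

\begin{proof}
Marks that have not yet been examined are independent Poisson. In either stage, a site that has been reached therefore adds new sites at a rate bounded uniformly in $L$. So the number of sites met is dominated by a Yule process run for time $2T$, and the clusters formed by short arrows have tight diameters. When a new long arrow is met, its other end is uniform on a translate of $\Lambda_L$, apart from the sites already examined. With probability tending to one it lies at distance at least $2\sqrt L$ from all of these. On this event we can couple the explorations step by step with independent limit explorations.
\end{proof}

Run the limit exploration without an invader, and let $\nu_t$ be the law of the configuration in one copy at time $t$ and $\rho(t)$ its density. A long resident arrow at time $t$ comes from a new copy, so its tail is occupied with probability $\rho(t)$, independently of everything else. Within a copy we therefore see nearest neighbour dynamics, together with immigration of residents onto vacant sites at rate $bRw\rho(t)$.

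The law $\nu_t$ is a limit of laws of one-type contact processes started from full occupancy. Hence it is invariant under the lattice symmetries, and it decreases stochastically to a law $\nu$ as $t\to\infty$. Let $\rho$ be the density of $\nu$. Since $\rho'(t)\ge b\rho(t)(Rw(1-\rho(t))-1)$, we have $\rho\ge1-1/(Rw)>0$. As the immigration rate converges, $\nu$ is stationary for the dynamics with constant immigration rate $bRw\rho$. It does not depend on $b$.

\begin{definition}[Colonies and their reproduction number]
Draw a resident configuration from $\nu$, and place an invader at the origin if the origin is vacant. Let both types die and use short arrows, and let residents immigrate at rate $bRw\rho$. The invaders in this process $(\xi_t)$ form a \emph{colony}, of size $N_t$ at time $t$. Its \emph{reproduction number} is
\[
 \CR:=aRw\int_0^\infty\E N_t\,dt .
\]
\end{definition}

This is the expected number of long invader arrows used by the colony. Comparison with a branching process gives $\E N_t\le e^{-at/2}$.

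\subsection{Expansion of the reproduction number}

\begin{proposition}[Invasion]\label{P:invasion}
As $p\to0$,
\[
 \CR=1+\frac{2d(2d-1)(R-1)}{3(R+2)}\cdot\frac{(a^2-b^2)\big(R^2(a-b)-4a-2bR\big)}{(a+bR)(2a+bR)(a+2bR)}\,p^4+O(p^5).
\]
In particular, $\CR>1$ for small $p$ if $a<b$, and also if $R^2(a-b)>4a+2bR$.
\end{proposition}

\begin{proof}
We compare the colony with the neutral case $a=b$.

\step0{Polynomials}
Let $I_x$ indicate an invader at $x$, let $\eta_x$ indicate that $x$ is vacant, and put $Z_x:=1-\rho-\eta_x$. A \emph{word} is a product of letters $I$ and $Z$ on distinct sites with at least one letter $I$. Words span the local functions that vanish in the absence of invaders. For such a function $F$ put
\[
 \la F\ra:=aRw\int_0^\infty\sum_{x\in\Z^d}\E\big[F(\xi_t(x+\cdot))\big]\,dt .
\]
This functional is invariant under the lattice symmetries and bounded on each word as $p\to0$, and $\CR=\la I_x\ra$.

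The generator is $\Omega=a\Oi+b\Or$, where $\Oi$ and $\Or$ collect the transitions of invaders and residents at unit speed. Each transition changes a single site, so both operators act on words by the product rule. With $u\sim x$ denoting neighbours, $\Or I_x=0$ and
\begin{align*}
 \Oi I_x=\Oi Z_x&=-I_x+Rp\,\eta_x\sum_{u\sim x}I_u,\\
 \Phi_x:=(\Oi+\Or)Z_x&=R\eta_x\Big(\rho+p\sum_{u\sim x}Z_u\Big)-Z_x-\rho .
\end{align*}
Dynkin's formula gives the balance equation
\begin{equation}\label{e:balance}
 \la\Omega F\ra+a\,\iota(F)=0,\qquad\iota(F):=Rw\sum_x\int\eta_xF(\xi^x)\,\nu(d\xi),
\end{equation}
where $\xi^x$ is $\xi$ with an invader placed at $x$. The term $\iota(F)$ does not depend on $a$ or $b$, and it vanishes on words with at least two letters $I$.

Let $\la\cdot\ra_0$ be the functional for $a=b$, and put $\Delta(F):=\la F\ra-\la F\ra_0$. Subtracting the two versions of \eqref{e:balance}, we obtain
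\begin{equation}\label{e:Delta}
 \Delta(\Omega F)=(a-b)\,\sigma(F),\qquad\sigma(F):=\la\Or F\ra_0 .
\end{equation}
Thus $\sigma$ is the reweighing term in this setting. Below, $x\sim y\sim z$ is a path with $x\ne z$, so that $x$ and $z$ are not neighbours. A string such as $IZZ$ stands for $I_xZ_yZ_z$, and $IZ$ stands for $I_xZ_y$.

\step1{The resident}
Stationarity of $\nu$ says that $\sum_{u\in S}\nu(\Phi_uZ_{S\setminus\{u\}})=0$ for finite $S$, where $Z_S:=\prod_{u\in S}Z_u$. For a single site this reads $\rho(R(1-\rho)-1)=2dRp\,\nu(Z_xZ_y)$. It follows that $\Phi_u=-RZ_u+O(p)$, and hence $\nu(Z_S)=O(p)$ for all $S\neq\emptyset$. In turn, $1-\rho=1/R+O(p^2)$ and
\begin{equation}\label{e:Phi}
 \Phi_x=-RZ_x+Rp\,\eta_x\sum_{u\sim x}Z_u+O(p^2).
\end{equation}
The remainder is an affine function of $Z_x$ with coefficients $O(p^2)$. We insert \eqref{e:Phi} into the stationarity equation and use that $\nu$ agrees with a product measure up to $O(p)$ on local functions. This gives
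\[
 \nu(Z_xZ_y)=p\rho/R^2+O(p^2),
\]
and $\nu(Z_S)=O(p^2)$ for all non-empty $S$ other than pairs of neighbours.

Using $Z^2=(1-2\rho)Z+\rho(1-\rho)$, we next find, modulo $O(p^3)$,
\begin{align*}
 \nu(\Phi_xZ_yZ_z)=\nu(Z_xZ_y\Phi_z)&=-R\,\nu(Z_xZ_yZ_z)+(1-2\rho)\,p^2\rho/R^2,\\
 \nu(Z_x\Phi_yZ_z)&=-R\,\nu(Z_xZ_yZ_z)-2\rho\,p^2\rho/R^2.
\end{align*}
These three quantities sum to zero. Therefore
\begin{equation}\label{e:flux}
 \nu(\Phi_xZ_yZ_z)=p^2\rho/(3R^2)+O(p^3).
\end{equation}

\step2{The neutral colony}
If $a=b$, a colony evolves like the family of one immigrant in the stationary resident process. Families are subcritical, so each individual in that process belongs to the family of exactly one immigrant. Immigration attempts have intensity $aRw\rho$. The Mecke formula thus gives
\begin{equation}\label{e:Mecke}
 \la I_xF\ra_0=\nu\big((1-\eta_x)F\big)/\rho
\end{equation}
for every local function $F$ of $\eta$. In particular $\la I_x\ra_0=1$.

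Let $X$ be a word with $j\ge2$ letters $I$ and $l$ letters $Z$. By \eqref{e:balance} and \eqref{e:Phi} we have $\la X\ra_0=O(p)$, and then
\begin{equation}\label{e:neutral}
 (j+lR)\la X\ra_0=Rp\sum_{s}\sum_{u\sim s}\la\eta_sX_{s\to u}\ra_0+O(p^3).
\end{equation}
Here $s$ runs over the sites of $X$, and $X_{s\to u}$ is the product obtained by moving the letter at $s$ to $u$. Together with \eqref{e:Mecke} and Step~1, this shows that $\la X\ra_0=O(p)$ for all words with at least two letters. Inserting that bound into \eqref{e:neutral}, we get modulo $O(p^2)$
\begin{equation}\label{e:first}
 \la II\ra_0=p,\qquad\la IZ\ra_0=p/R^2,\qquad\la I_sZ_yZ_z\ra_0=p\rho/R^2\quad(s\ne y,z),
\end{equation}
while every word with at least two letters that is not of one of these forms has value $O(p^2)$.

We insert \eqref{e:first} into \eqref{e:neutral} once more and list the contributions of $s=x,y,z$ in this order. Modulo $O(p^3)$,
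\begin{equation}\label{e:triples}
\begin{aligned}
 3\la III\ra_0&=p^2(1+0+1)=2p^2,\\
 (R+2)\la IZI\ra_0&=p^2\big(\tfrac1R+0+\tfrac1R\big)=2p^2/R,\\
 (R+2)\la IIZ\ra_0&=p^2\big(\tfrac1{R^2}-\tfrac\rho R+\tfrac1R\big)=2p^2/R^2.
\end{aligned}
\end{equation}

\step3{The reweighing term}
We first show that $\sigma$ vanishes on words with at most two letters. This is clear for words without a letter $Z$. For $s\ne t$ we have $\sigma(I_sZ_t)=\la I_s\Phi_t\ra_0-\la I_s\Oi I_t\ra_0$. The first term is zero by \eqref{e:Mecke}, the stationarity equation for $(1-\eta_s)(1-\eta_t)$, and the reflection that exchanges $s$ and $t$. The second term is zero by \eqref{e:balance} for $I_sI_t$ and the same reflection.

Next we show that $\sigma(X)=O(p^2)$ for all words. By the product rule, $\sigma(X)$ is a sum of terms
\begin{equation}\label{e:sigmaterm}
 \la U\,\Or Z_t\ra_0=-R\la UZ_t\ra_0+\la UI_t\ra_0+Rp\sum_{u\sim t}\la U\eta_t(Z_u-I_u)\ra_0+O(p^2),
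\end{equation}
where $U$ is a word that does not use the site $t$. By Step~2 all summands are $O(p^2)$, unless $U=I_u$ or $U=I_sZ_u$ with $u\sim t$. To order $p$, the right side of \eqref{e:sigmaterm} equals $-p/R+p-p\rho$ in the first case and $-p\rho/R+0+p\rho(1-\rho)$ in the second. Both expressions are $O(p^2)$.

Finally we need three values modulo $O(p^3)$. Put $q_R:=(R-1)/(3(R+2))$. If $U$ has two letters $I$, the error in \eqref{e:sigmaterm} is $O(p^3)$. So \eqref{e:triples} gives
\begin{align*}
 \sigma(IIZ)&=-R\la IIZ\ra_0+\la III\ra_0-\rho p^2=-q_Rp^2,\\
 \sigma(IZI)&=-R\la IZI\ra_0+\la III\ra_0=2q_Rp^2.
\end{align*}
For $IZZ$ we write $\Or Z=\Phi-\Oi I$. By \eqref{e:Mecke}, stationarity and \eqref{e:flux},
\[
 \la I_x(\Phi_yZ_z+Z_y\Phi_z)\ra_0=-\nu(\Phi_xZ_yZ_z)/\rho=-p^2/(3R^2).
\]
By \eqref{e:first} we have $\la I_x(\Oi I_y)Z_z\ra_0=-\la IIZ\ra_0-p^2\rho/R$ and $\la I_xZ_y\Oi I_z\ra_0=-\la IZI\ra_0+p^2/R$. Altogether,
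\[
 \sigma(IZZ)=\frac{p^2}{R^2}\Big(-\frac13-1+\frac{2(R+1)}{R+2}\Big)=\frac{2q_Rp^2}{R^2}.
\]

\step4{From three sites back to one}
We solve \eqref{e:Delta}, using
\begin{align*}
 \Omega I_x&=-aI_x+aRp\,\eta_x\sum_{u\sim x}I_u,\\
 \Omega Z_x&=-bRZ_x-(a-b)I_x+Rp\,\eta_x\sum_{u\sim x}\big(bZ_u+(a-b)I_u\big)+O(p^2).
\end{align*}
Let $X$ have $j$ letters $I$ and $l$ letters $Z$, and let $X'$ run over the words obtained from $X$ by changing one $Z$ into an $I$. Then
\begin{equation}\label{e:triang}
 (ja+lbR)\Delta(X)+(a-b)\sum_{X'}\Delta(X')=-(a-b)\sigma(X)+e,
\end{equation}
where $e$ is a finite combination of values of $\Delta$ on words, with coefficients $O(p)$. Two rounds of induction on $l$ show that $\Delta(X)=O(p^2)$ for all words. Since $\sigma$ vanishes on words with at most two letters, a third round gives $\Delta(X)=O(p^3)$ for these.

Modulo $O(p^3)$, equation \eqref{e:triang} and Step~3 yield $\Delta(III)=0$ and
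\begin{align*}
 (2a+bR)\big(\Delta(IIZ)+\Delta(IZI)\big)&=-(a-b)q_Rp^2,\\
 (a+2bR)\Delta(IZZ)&=(a-b)q_Rp^2\Big(\frac{a-b}{2a+bR}-\frac2{R^2}\Big).
\end{align*}
For two neighbouring letters, only the paths of three sites contribute to $e$ at order $p^3$. Each end of an edge has $2d-1$ further neighbours, and $\eta=1-\rho-Z$. Hence, modulo $O(p^4)$,
\begin{align*}
 \Delta(II)&=-(2d-1)Rp\,\Delta(IZI),\\
 (a+bR)\Delta(IZ)+(a-b)\Delta(II)&=-(2d-1)Rp\big[(a+b)\Delta(IZZ)+(a-b)\Delta(IZI)\big].
\end{align*}
So $(a+bR)\Delta(IZ)=-(2d-1)Rp\,(a+b)\Delta(IZZ)+O(p^4)$. For a single letter, \eqref{e:Delta} is the exact equation $\Delta(I)=2dRp\,[(1-\rho)\Delta(I)-\Delta(IZ)]$. We conclude that
\[
 \CR-1=\Delta(I)=2d(2d-1)R^2p^2\,\frac{a+b}{a+bR}\,\Delta(IZZ)+O(p^5),
\]
which is the claimed formula.
\end{proof}

\begin{remark}[Two consistency checks]
The following formal limits are not used in the proofs, but they test both constants by separate one-type expansions. On the line, let $b\to0$. Then the fast type is a contact process on a half-line in equilibrium, and $\eps^{-1}$ times the probability that its first site is vacant is $1+\frac12\eps+\frac14\eps^2+\frac7{32}\eps^3+\frac{49}{192}\eps^4+\cdots$. The birth rate that the slow front needs in order to stand still has the same expansion, with $\frac{54}{192}$ in place of $\frac{49}{192}$. The difference $\frac5{192}$ is the value of \eqref{e:c} at $b=0$. In Proposition~\ref{P:invasion}, let $d=1$ and $b\to0$. Then the colony is a contact process on a frozen vacant interval. Summing over intervals gives $\CR=1+\frac13(R-1)(R-2)p^4+\cdots$, in agreement with the formula.
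\end{remark}

\section{Finishing up (Proofs of Theorems~\ref{T:line} and~\ref{T:coex})}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:line}]
We have $R_1=R_2+\theta R_2^{-3}$ and $|c|\le\frac1{16}$. By Remark~\ref{R:mono} it suffices to treat $\theta=-c\pm K\eps$. Choose $K$ by Proposition~\ref{P:speed} so that, for small $\eps$ and $v:=\eps^6$, every admissible law satisfies $\pm\mu(V)\ge4v$. We treat the upper sign. For the lower one, reflect space and exchange the types in what follows.

\step1{A corrector}
We claim that there are a local function $F$ and finitely many $M_A\ge0$ such that
\begin{equation}\label{e:corrector}
 V+\CL F+\sum_AM_A\big(\eta_A-u_{|A|}\big)\ge3v\qquad\text{on }\{0,1\}^{\Z+1/2}.
\end{equation}
Otherwise the convex set of all functions $V-3v+\CL F+\sum_AM_A(\eta_A-u_{|A|})$ is disjoint from the open cone of strictly positive continuous functions. By the Hahn--Banach theorem there is then a probability measure $\mu$ under which all of them have non-positive expectation. Scaling $F$ and $M_A$ shows that $\mu$ is admissible. Taking $F=0$ and $M_A=0$ gives $\mu(V)\le3v$, a contradiction.

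\step2{A long interval grows}
Start with type $1$ on $[-n,n]$ and type $2$ everywhere else. Place markers at $z_0^\pm=\pm(n+\frac12)$, and move each of them whenever a birth crosses it. Choose $W$ so that $V$, $F$ and $\CL F$ depend only on $[-W,W]$. Stop the markers at the first time $\zeta$ at which their distance is at most $W+2$. Up to this time, the individuals between the markers are exactly those of type $1$.

Let $\eta_t$ be the vacancy configuration seen from $z_t^+$. The process
\[
 z^+_{t\wedge\zeta}+F(\eta_{t\wedge\zeta})-\int_0^{t\wedge\zeta}(V+\CL F)(\eta_s)\,ds
\]
is a martingale whose jumps have bounded size and bounded rate. Its increment since time $0$ is therefore negligible. With \eqref{e:corrector} and Proposition~\ref{P:crude} we obtain $z_t^+\ge n+3vt-Y_t$ for $t\le\zeta$, where $Y$ is negligible uniformly in $n$. Chebyshev's inequality on the time intervals $[0,n]$ and $[2^in,2^{i+1}n]$, $i\ge0$, gives
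\[
 \PP\big(Y_t>n/2+vt\text{ for some }t\big)\le C/n .
\]
The same applies to $-z^-$. So with probability at least $1-2C/n$ we have $\pm z_t^\pm\ge n/2+2vt$ for all $t\le\zeta$. If $n>W+2$, this forces $\zeta=\infty$.

\step3{General initial configurations}
Suppose that $\xi_0$ has infinitely many individuals of type $1$. Around each of them, a suitable finite sequence of $2$-crosses and $1$-arrows, with no other marks interfering, fills an interval of $2n+1$ sites with type $1$ by time $1$. These events have probability bounded away from zero, and are independent for distant individuals. So $\xi_1$ almost surely contains such an interval.

By the Markov property and Remark~\ref{R:mono}, the process from time $1$ on dominates a translate of the process in Step~2. Hence type $2$ is absent from $[-vt,vt]$ for all large $t$ with probability at least $1-2C/n$. In the dominated process the origin is vacant with probability at most $\frac12$, by Proposition~\ref{P:crude}. So $\liminf_t\PP(\xi_t(0)=1)\ge\frac12-2C/n$. Now let $n\to\infty$.
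\end{proof}

For the second theorem we use the comparison with oriented percolation in the following form \cite[Theorems~4.2 and~4.3]{Dur95}.

\begin{proposition}[Block construction]\label{P:block}
For each $M$ there is a $\gamma>0$ with the following property. Let $\mathcal H$ be a set of configurations determined by the sites in $[-L,L]^d$. Suppose that for each $\xi_0\in\mathcal H$ there is an event of probability at least $1-\gamma$, determined by the marks in $[-ML,ML]^d\times[0,T]$, on which $\xi_T$ lies in both translates of $\mathcal H$ by $\pm2Le_1$. If the initial law is a translation invariant product measure that charges $\mathcal H$, then $\liminf_n\PP(\xi_{2nT}\in\mathcal H)\ge\frac{19}{20}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:coex}]
Take type $2$ as the invader, or type $1$ if the condition in (ii) holds. By Proposition~\ref{P:invasion} we may fix $p$ so small that $\CR>1$. We show that the invader persists.

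\step1{Growth in the long range limit}
Consider the limit exploration of one seed. An \emph{attempt} is a long invader arrow whose tail carries an invader. An attempt at time $s$ lands in a new copy whose configuration has law $\nu_s$, and founds a colony there if its head is vacant. As $s\to\infty$, the law $\nu_s$ tends to $\nu$ and the immigration rate tends to $bRw\rho$. Since $\CR>1$, there are therefore $S,T_0>0$ and $r>1$ such that every attempt at a time $s\ge S$ causes on average at least $r$ daughter attempts during $[s,s+T_0]$.

The seed makes an attempt during $[S,S+1]$ with positive probability. The expected number of descendants of such attempts in generation $n$ during $[S,S+1+nT_0]$ is thus at least a constant times $r^n$. For some subinterval $[T-1,T]$ it is at least a constant times $r^n/n$. Each attempt in that subinterval founds a colony that is alive at time $T$ with probability at least $(1-\rho(S))e^{-a}>0$.

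The displacement of this colony is an independent sum of $n+1$ uniform vectors. By the local limit theorem, the colony lies in a given one of the two cubes $\pm2e_1+(-1,1)^d$ with probability at least a constant times $n^{-d/2}$, uniformly over seeds in $[-1,1]^d$. Fix $n$, and with it $T$, so that the expected number of living colonies in each cube at time $T$ is at least $2$ for all such seeds.

\step2{The block event}
The total number of colonies has a finite second moment, by the comparison with a Yule process. So we can choose $M$ such that the expected numbers in Step~1 remain at least $\frac32$ if we discard a seed whenever its exploration reaches distance $M-2$ from it. Take $\gamma$ from Proposition~\ref{P:block} for this $M$. By Chebyshev's inequality we can choose $N$ so that $N$ independent seeds in $[-1,1]^d$, after this discarding, produce at least $N$ living colonies in each cube with probability at least $1-\gamma/2$. We also take $N$ so large that at least one of $N$ invaders lives for time $2T$ with probability at least $\frac9{10}$.

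Let $\mathcal H$ be the set of configurations with $N$ invaders in $[-L,L]^d$ at mutual distances at least $\sqrt L$. Given $\xi_0\in\mathcal H$, use these as seeds. By Remark~\ref{R:mono}, the invaders at time $T$ include those in each of the $N$ processes started from a single seed among residents. Consider the event that the seeds whose explorations stay within distance $(M-2)L$ produce $N$ invaders at mutual distances at least $\sqrt L$ in each of the boxes $\pm2Le_1+[-L,L]^d$. It is determined by the marks in $[-ML,ML]^d\times[0,T]$.

By Lemma~\ref{L:limit} and compactness of the set of rescaled seed positions, this event has probability larger than $1-\gamma$ for all large $L$ and all choices of seeds. For fixed $L$ there are finitely many choices, and the law of the marks in a finite box is continuous in $(R_1,R_2)$ for the total variation distance. So the bound remains valid in a neighbourhood of $(R,R)$.

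\step3{Conclusion}
Proposition~\ref{P:block} and the second condition on $N$ give, for every translation invariant product initial law with a positive density of invaders,
\begin{equation}\label{e:present}
 \liminf_{t\to\infty}\PP\big([-L,L]^d\text{ contains an invader at time }t\big)\ge\tfrac{19}{20}\cdot\tfrac9{10}>\tfrac45 .
\end{equation}
By translation invariance the invader persists. This proves (i) and the first part of (ii).

Under the condition in (ii), take $L$ and the neighbourhood so that \eqref{e:present} holds for both types, and start from a product law that charges both. The process is Feller, so a limit point of the time averages of its laws is stationary and translation invariant. It gives probability at least $\frac35$ to the presence of both types in $[-L,L]^d$. The configurations in which one type is missing form an absorbing set. Conditioning on the complement of this set therefore yields a translation invariant stationary law under which both types are almost surely present.
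\end{proof}

\begin{thebibliography}{MPV19}

\bibitem[BDS89]{BDS89} M.~Bramson, R.~Durrett and G.~Swindle. Statistical mechanics of crabgrass. \emph{Ann. Probab.} 17, 1989.

\bibitem[CD06]{CD06} B.~Chan and R.~Durrett. A new coexistence result for competing contact processes. \emph{Ann. Appl. Probab.} 16, 2006.

\bibitem[CDL09]{CDL09} B.~Chan, R.~Durrett and N.~Lanchier. Coexistence for a multitype contact process with seasons. \emph{Ann. Appl. Probab.} 19, 2009.

\bibitem[CS09]{CS09} J.~T. Cox and R.~B. Schinazi. Survival and coexistence for a multitype contact process. \emph{Ann. Probab.} 37, 2009.

\bibitem[Dur84]{Dur84} R.~Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} 12, 1984.

\bibitem[Dur95]{Dur95} R.~Durrett. Ten lectures on particle systems. In \emph{Lectures on Probability Theory (Saint-Flour, 1993)}, Lecture Notes in Math. 1608. Springer, 1995.

\bibitem[Dur02]{Dur02} R.~Durrett. Mutual invadability implies coexistence in spatial models. \emph{Mem. Amer. Math. Soc.} 156, 2002.

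\bibitem[Dur09]{Dur09} R.~Durrett. Coexistence in stochastic spatial models. \emph{Ann. Appl. Probab.} 19, 2009.

\bibitem[DJ07]{DJ07} R.~Durrett and P.~Jung. Two phase transitions for the contact process on small worlds. \emph{Stochastic Process. Appl.} 117, 2007.

\bibitem[DS00]{DS00} R.~Durrett and R.~B. Schinazi. Boundary modified contact processes. \emph{J. Theoret. Probab.} 13, 2000.

\bibitem[Gil74]{Gil74} J.~H. Gillespie. Natural selection for within-generation variance in offspring number. \emph{Genetics} 76, 1974.

\bibitem[JD93]{JD93} I.~Jensen and R.~Dickman. Time-dependent perturbation theory for nonequilibrium lattice models. \emph{J. Statist. Phys.} 71, 1993.

\bibitem[KW17]{KW17} S.~Kliem and A.~Winter. Evolving phylogenies of trait-dependent branching with mutation and competition. Part~I: Existence. arXiv preprint, 2017.

\bibitem[MPV19]{MPV19} T.~Mountford, P.~L. Barrios Pantoja and D.~Valesin. The asymmetric multitype contact process. \emph{Stochastic Process. Appl.} 129, 2019.

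\bibitem[Neu92]{Neu92} C.~Neuhauser. Ergodic theorems for the multitype contact process. \emph{Probab. Theory Related Fields} 91, 1992.

\bibitem[OD17]{OD17} M.~M. de Oliveira and R.~Dickman. The advantage of being slow: the quasi-neutral contact process. \emph{PLoS ONE} 12, 2017.

\bibitem[PQ07]{PQ07} T.~L. Parsons and C.~Quince. Fixation in haploid populations exhibiting density dependence II: the quasi-neutral case. \emph{Theor. Popul. Biol.} 72, 2007.

\bibitem[Sto20]{Sto20} J.~P. Stover. A stochastic comparison result for the multitype contact process with unequal death rates. \emph{Statist. Probab. Lett.} 162, 2020.

\bibitem[Val10]{Val10} D.~Valesin. Multitype contact process on $\Z$: extinction and interface. \emph{Electron. J. Probab.} 15, 2010.

\end{thebibliography}

\end{document}
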